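\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\mf}{\mathfrak}
\newcommand{\g}{\mf{g}}
\newcommand{\s}{\mf{s}}
\newcommand{\z}{\mf{z}}
\newcommand{\p}{\mf{p}}
\newcommand{\m}{\mf{m}}
\newcommand{\uu}{\mf{u}}
\newcommand{\ttt}{\mf{t}}
\newcommand{\OO}{\mathcal{O}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\title[The Zariski closure in polynomial time]{Computing the Zariski closure of a matrix group in polynomial time}
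\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be the Zariski closure of a group generated by finitely many matrices
over a number field. We compute the Lie algebra of $G$, and decide membership in
its identity component, in deterministic polynomial time. The components can be
listed in time polynomial in the input size and their number. That number can be
computed, and membership in $G$ decided, in Las Vegas polynomial time. The size
of the matrices and the field are part of the input.
\end{abstract}

\maketitle

\section{Introduction}

In this paper an {\em algebraic group} is a Zariski closed subgroup $G$ of some
$\GL(n,\C)$. We write $G^\circ$ for its identity component and $\Lie(G)$ for its
Lie algebra. When $G$ is defined over $\Q$ we usually identify $\Lie(G)$ with its
rational form. Our reference for algebraic groups is \cite{borel}.

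Let $K\subset\C$ be a number field, given by a primitive element, and let
$g_1,\ldots,g_s\in\GL(n,K)$. Let $\Gamma$ be the group they generate, $G$ its
Zariski closure, and $N=|G/G^\circ|$. We study the cost of computing $G$ in terms
of the total bit size $\sigma$ of the input. None of $n$, $s$, $K$ is fixed.

Derksen, Jeandel and Koiran \cite{djk} proved that $G$ is computable. The best
general complexity bound known to us is due to Nosan, Pouly, Schmitz,
Shirmohammadi and Worrell \cite{nosan}. In the corrected version of their paper,
equations for $G$ are obtained in tenfold exponential time when $K=\Q$. De Graaf
\cite{degraaf} gave an algorithm without Gr\"obner bases, and proved that it
terminates and is correct, with no bound on the running time. Efficient
algorithms are known for particular questions about $G$: whether it is finite
\cite{bbr}, whether it is virtually solvable \cite{beals}, and whether it equals
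a given almost simple group \cite{rivin}.

Equations for $G$ may need exponential degree (Section \ref{sec:exa}). We
therefore adopt the output format of \cite{degraaf}, which consists of a basis of
$\Lie(G)$ and a set of representatives for $G/G^\circ$. We prove the following.
\begin{enumerate}
\item A basis of $\Lie(G)$ can be computed, and membership in $G^\circ$ decided,
in deterministic polynomial time. Representatives for $G/G^\circ$ can be computed
in deterministic time $(\sigma N)^{O(1)}$ (Theorem \ref{thm:main}). So the problem
of \cite{degraaf} is solved in time polynomial in the input and output sizes.
\item The vanishing ideal of $G$ can be computed in time $2^{\sigma^{O(1)}}$
(Corollary \ref{cor:ideal}).
\item Although $N$ can be exponentially large, it can be computed, and membership
in $G$ decided, in Las Vegas polynomial time (Theorem \ref{thm:count}).
\end{enumerate}
We do not obtain a deterministic algorithm in (3). What we prove is a
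deterministic reduction to the case of finite matrix groups, where we use the Las
Vegas algorithm of Beals and Babai \cite{bb}.

The algorithm of \cite{degraaf} enumerates words in the generators and works in
splitting fields of matrices. Either step can be exponentially expensive, and we
avoid both when computing $\Lie(G)$. Section \ref{sec:tori} shows how to find
multiplicative relations without a splitting field, and Section \ref{sec:in}
applies this to the membership test of \cite{degraaf}. Section \ref{sec:red}
finds $\Lie(G)$ when $G$ is reductive, and Section \ref{sec:unip} deals with the
unipotent radical. These parts are assembled in Section \ref{sec:main}. Section
\ref{sec:count} counts the components, and Section \ref{sec:exa} has examples.

We use the following deterministic polynomial-time algorithms.
\begin{itemize}
\item Linear algebra over $\Z$ and over number fields, Jordan decomposition,
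lattice reduction \cite{lll}, factorization of polynomials over number fields,
and approximation of their roots.
\item Computing the smallest subspace that contains given vectors and is stable
under given matrices. It is spanned by images under words shorter than the
dimension, so sizes stay polynomial. This also yields the associative algebra and
the Lie algebra generated by given matrices.
\item Computing the radical of a matrix algebra over $\Q$, and the primitive
central idempotents of a semisimple one \cite{fr}.
\item Deciding whether a finitely generated subgroup of $\GL(n,\Q)$ is finite
\cite{bbr}.
\item Computing a Cartan subalgebra of a Lie algebra over $\Q$, or over $\F_p$
when $p$ exceeds the dimension \cite{gir}.
\end{itemize}

\section{Multiplicative relations and tori}\label{sec:tori}

An algebraic number is given by its minimal polynomial and a rational disc
isolating it from its conjugates. Ge \cite{ge} computes multiplicative relations
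in polynomial time for elements of a given number field. For the eigenvalues of
an $n\times n$ matrix, that field can have degree $n!$. We use instead a quadratic
form, whose Gram matrix involves only two numbers at a time. It is a variant of
the $L^2$ height studied in \cite{fm}, and the pigeonhole argument below is of the
kind used in \cite{masser}. Recent work of Combot on relations between roots of a
polynomial is mentioned in \cite[\S 4]{degraaf}. We have not been able to consult
it, and claim no priority for that case of the next theorem.

\begin{theorem}\label{thm:rel}
Given nonzero algebraic numbers $\alpha_1,\ldots,\alpha_m$, a basis of
$$\Lambda=\{e\in\Z^m\mid \alpha^e=1\},\qquad \alpha^e=\textstyle\prod_i\alpha_i^{e_i},$$
can be computed in deterministic polynomial time.
\end{theorem}

\begin{proof}
Let $D=\prod_i(\deg\alpha_i)!$. This bounds the degree of the Galois closure $L$
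of $\Q(\alpha_1,\ldots,\alpha_m)$, and $\log D$ is polynomially bounded. Let
$\Lambda_0$ be the lattice of those $e$ for which $\alpha^e$ is a root of unity.
We first compute $\Lambda_0$.

For $\gamma\in L^\times$ with conjugates $\gamma_1,\ldots,\gamma_d$ put
$$Q_\infty(\gamma)=\frac1d\sum_j(\log|\gamma_j|)^2,\qquad
Q_p(\gamma)=\frac1d\sum_j v_p(\gamma_j)^2,$$
where $v_p$ extends the $p$-adic valuation to $L$. Both can be written as averages
over $\mathrm{Gal}(L/\Q)$. So they are positive semidefinite quadratic forms on
$L^\times$, and we pull them back to $\Z^m$ by $e\mapsto\alpha^e$. Their Gram
matrices are determined by their values on the $\alpha_i$ and the
$\alpha_i\alpha_j$.

Compute the primitive integral minimal polynomials of these numbers. By factor
refinement \cite{bds}, compute pairwise coprime integers $q_1,\ldots,q_t>1$ such
that every nonzero coefficient is, up to sign, a product of powers of the $q_k$.
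For a prime $p\mid q_k$, each of the $p$-adic Newton polygons is obtained by
scaling with $v_p(q_k)$ a polygon that we can read off from the exponents of
$q_k$. Hence the form $Q^{(k)}=Q_p/v_p(q_k)^2$ on $\Z^m$ does not depend on the
choice of $p\mid q_k$, and we can compute its rational Gram matrix. At all other
primes the $\alpha_i$ are units. Set $Q=Q_\infty+\sum_kQ^{(k)}$. Its Gram matrix
can be approximated to any polynomial number of bits.

Clearly $Q$ vanishes on $\Lambda_0$. Let $e\notin\Lambda_0$. If $\alpha^e$ is not a
unit, then $Q(e)\geq1/b$, where $b$ is a common denominator of the Gram matrices
of the $Q^{(k)}$. If it is a unit, of degree $d\le D$, then by \cite{bm} it has a
conjugate of modulus greater than $1+(30d^2\log6d)^{-1}$. This gives
$Q(e)\geq120^{-2}D^{-7}$. So we know a rational $\eta>0$ of polynomial size with
\begin{equation}\label{eq:gap}
Q(e)\geq\eta\quad\text{for all }e\in\Z^m\setminus\Lambda_0.
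\end{equation}

Let $C\geq\eta$ bound the $Q(\alpha_i)$, and let $R=\lceil(2m\sqrt{C/\eta})^m\rceil$.
Let $I$ index a maximal multiplicatively independent subset of the $\alpha_i$,
and put $r=|I|$. For $j\notin I$ consider the $(R+1)^{r+1}$ vectors supported on
$I\cup\{j\}$ with entries in $\{0,\ldots,R\}$. With respect to $Q$ they lie in a
Euclidean ball of dimension at most $r$ and radius $mR\sqrt C$. Such a ball holds
at most $(1+2mR\sqrt{C/\eta})^r<(R+1)^{r+1}$ points at mutual distance at least
$\sqrt\eta$. So two of the vectors are congruent modulo $\Lambda_0$, and they
differ in coordinate $j$. Thus $\Lambda_0$, which has rank $m-r$, contains $m-r$
independent vectors with entries bounded by $R$.

Put $\epsilon=\eta/(2^{m+1}mR^2)$ and compute a rational form $Q'$ with
$$Q(e)+\epsilon|e|^2\leq Q'(e)\leq Q(e)+3\epsilon|e|^2 .$$
Let $b_1,\ldots,b_m$ be an LLL-reduced basis of $\Z^m$ for $Q'$. By
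\cite[(1.12)]{lll} we have $Q'(b_j)\leq2^{m-1}\cdot3\epsilon mR^2<\eta$ for
$j\leq m-r$. By \eqref{eq:gap} these $b_j$ lie in $\Lambda_0$. They are part of a
basis of $\Z^m$, so they form a basis of $\Lambda_0$. The other $b_j$ have
$Q'(b_j)\geq\eta$, so we can tell the two kinds apart.

For $j\le m-r$ the root of unity $\alpha^{b_j}$ lies in $L$, so its order is at
most $2D^2$. We can therefore recover $\frac1{2\pi}\arg\alpha^{b_j}\in\Q/\Z$
exactly, by continued fractions, from approximations to the $\arg\alpha_i$ of
polynomial precision. Then $\Lambda$ is the kernel of an explicit homomorphism
$\Lambda_0\to\Q/\Z$.
\end{proof}

Let $F$ be a commutative semisimple unital subalgebra of $M_n(\Q)$. We can find an
integer matrix $\theta$ with $F=\Q[\theta]$, by trying multiples of
$\sum_it^ib_i$ for a basis $(b_i)$ and small integers $t$. The set
$\Sigma=\Hom(F,\C)$ corresponds to the roots of the minimal polynomial $f$ of
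$\theta$, and $F\otimes\C=\C^\Sigma$. For a subtorus $T$ of $(F\otimes\C)^\times$
put
$$\Lambda(T)=\Big\{a\in\Z^\Sigma\;\Big|\;\prod_{\mu}\mu(t)^{a_\mu}=1\text{ for all }t\in T\Big\},
\qquad Y(T)=\Lambda(T)^\perp\subset\Q^\Sigma.$$
Then $T$ is defined by the equations in $\Lambda(T)$, we have
$\Lambda(T)=Y(T)^\perp\cap\Z^\Sigma$, and $Y(T)$ spans $\Lie(T)$ over $\C$
(\cite[\S 2]{degraaf}).

\begin{lemma}\label{lem:torus}
Suppose that $T$ is defined over $\Q$, with Lie algebra $\ttt\subset F$. From a
basis of any one of $\ttt$, $Y(T)$, $\Lambda(T)$ we can compute bases of the
other two in polynomial time.
\end{lemma}

\begin{proof}
Only the passage between $\ttt$ and $Y(T)$ needs proof. The form
$\mathrm{Tr}_{F/\Q}(xy)$ extends to the standard form on $\C^\Sigma$, which is
nondegenerate on $Y(T)\otimes\C=\ttt\otimes\C$. The orthogonal projection onto
this space has a rational matrix $P$ in the standard basis, and a rational matrix
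$P'$ in the basis $(\theta^j)$. We have $PW=WP'$ with $W=(\mu(\theta)^j)$. The
entries of $W$ and of $\mathrm{disc}(f)W^{-1}$ are algebraic integers. So if $b$ is
a common denominator of one of $P,P'$, then $b\cdot\mathrm{disc}(f)$ is one of the
other. Hence each is obtained from the other by numerical evaluation and rounding.
\end{proof}

\section{Deciding membership in a connected group}\label{sec:in}

The next algorithm is that of \cite[\S 3]{degraaf}, with its last step replaced.

\begin{prop}\label{prop:in}
Given the Lie algebra $\mf h$ of a connected group $H\subset\GL(n,\C)$ defined over
$\Q$, and $h\in\GL(n,\Q)$, we can decide in polynomial time whether $h\in H$.
\end{prop}

\begin{proof}
Let $h=h_sh_u$ be the Jordan decomposition. Then $h\in H$ if and only if
$\log h_u\in\mf h$ and $h_s\in H$. If $h_s$ does not normalize $\mf h$ then
$h_s\notin H$. Otherwise compute a Cartan subalgebra of
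$\{x\in\mf h\mid xh_s=h_sx\}$, and the span $\ttt$ of the semisimple parts of a
basis of it. By \cite[Theorem 3.1]{degraaf}, $\ttt$ is the Lie algebra of a torus
$T$, and $h_s\in H$ if and only if $h_s\in T$.

The algebra $F$ generated by $\ttt$ and $h_s$ is commutative and semisimple. Lemma
\ref{lem:torus} gives $\Lambda(T)$, and Theorem \ref{thm:rel} gives the lattice of
relations among the $\mu(h_s)$, $\mu\in\Sigma$. We have $h_s\in T$ exactly when the
first lattice is contained in the second.
\end{proof}

\section{Computing the Lie algebra of a reductive closure}\label{sec:red}

In this section $K=\Q$ and $\Gamma$ acts semisimply on $V=\Q^n$. So $G$ is
reductive, and $\g=\Lie(G)=\s\oplus\z$ with $\s$ semisimple and $\z$ the centre.

\begin{lemma}\label{lem:fix}
Let $W$ be an algebraic representation of $G$ over $\Q$, given by the matrices of
the $g_i$. Then the fixed space $W^{G^\circ}$ can be computed in polynomial time.
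\end{lemma}

\begin{proof}
The module $W$ is semisimple and $W^{G^\circ}$ is a submodule. The group $G^\circ$
acts trivially on a module if and only if $\Gamma$ acts on it through a finite
group. So $W^{G^\circ}$ is the sum of the isotypic components on which $\Gamma$ has
finite image. We get the components from the central idempotents of the algebra
generated by the $g_i$ on $W$, and test each of them by \cite{bbr}.
\end{proof}

In particular we can compute
$$C_1=\End(V)^{G^\circ},\qquad C_2=\End(V\otimes V)^{G^\circ}.$$
The commutant $A$ of $C_1$ is the unital algebra generated by $\g$. Let $E$ be the
centre of $A$. It is commutative and semisimple, contains $\z$, is centralized by
$G^\circ$, and is normalized by $G$. Recognizing a Lie algebra from the commutant
of a tensor square is a known idea; see \cite{katz,zz}.

\begin{lemma}\label{lem:ss}
Let $\mf n=\{x\in A\mid x\otimes1+1\otimes x\text{ commutes with }C_2\}$. Then
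$\s=[\mf n,\mf n]$.
\end{lemma}

\begin{proof}
Clearly $\s\subset\mf n$. Let $(x_i)$, $(x^i)$ be bases of $\s$ that are dual for
the Killing form. Then $\sum_ix_i\otimes x^i\in C_2$, so every $x\in\mf n$
satisfies
$$\sum_i[x,x_i]\otimes x^i+\sum_ix_i\otimes[x,x^i]=0.$$
Reducing the first tensor factor modulo $\s$ shows that $[x,x_i]\in\s$ for all $i$.
Derivations of $\s$ are inner, so $x=y+z$ with $y\in\s$ and $z\in A$ centralizing
$\s$. As $z$ also commutes with $\z\subset E$, it lies in $E$. Hence
$\s\subset\mf n\subset\s\oplus E$, and the lemma follows.
\end{proof}

To find $\z$, and later the unipotent radical, we need a way to select a cocycle in
each cohomology class that commutes with passing to quotient modules. The
following is an algebraic substitute for taking the harmonic representative.

Suppose that $\Gamma$ acts semisimply on a rational vector space, with $g_i$ acting
as $\gamma_i$, and let $R$ be the algebra generated by the $\gamma_i$. The image
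$\sum_iR(\gamma_i-1)$ of the augmentation ideal is a two-sided ideal of $R$. Its
identity element $e$ is a central idempotent. By linear algebra we find $e$, and
$r_1,\ldots,r_s\in eR$ with
\begin{equation}\label{eq:r}
\sum_ir_i(\gamma_i-1)=e.
\end{equation}
On every $R$-module, $1-e$ is a projection onto the vectors fixed by $\Gamma$.

Write $E$ as a product of fields $E_j$. Accordingly $V=\bigoplus V_j$, and we put
$d_j=\dim_{E_j}V_j$. The group $G$ acts semilinearly on
\begin{equation}\label{eq:det}
\det\nolimits_EV=\bigoplus_j\textstyle\bigwedge^{d_j}_{E_j}V_j,
\end{equation}
which is a free $E$-module of rank one. Fix a generator $\delta$, and define
$c(g)\in E^\times$ for $g\in\Gamma$ by $g\delta=c(g)\delta$. Then
$c(gh)=c(g)\cdot gc(h)g^{-1}$, and the $c(g_i)$ are computed as determinants over
the $E_j$. On $\Gamma^\circ=\Gamma\cap G^\circ$ the map $c$ is the restriction of
the algebraic homomorphism $\det_E:G^\circ\to(E\otimes\C)^\times$. Let $T$ be the
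image of this homomorphism. Its differential kills $\s$, and on $\z$ it is
multiplication by $d=(d_j)\in E^\times$. Hence
\begin{equation}\label{eq:z}
\z=d^{-1}\Lie(T).
\end{equation}

Let $\Sigma=\Hom(E,\C)$. The group $\Gamma/\Gamma^\circ$ permutes $\Sigma$, and we
choose $r_i$ as in \eqref{eq:r} for the module $\Q^\Sigma$. Let $\mathcal A$ be the
$\Q$-vector space $\overline\Q^\times\otimes_\Z\Q$, written additively. Through
$x\mapsto(\mu(x))_{\mu\in\Sigma}$ we regard $c$ as a cocycle with values in
$\Q^\Sigma\otimes\mathcal A$. Put
$$y=\sum_ir_ic(g_i),\qquad c'(g)=c(g)-(g-1)y.$$
Then $\sum_ir_ic'(g_i)=y-ey=0$.

\begin{lemma}\label{lem:centre}
$Y(T)$ is the smallest $\Gamma$-submodule $Y'$ of $\Q^\Sigma$ such that
$c'(g_i)\in Y'\otimes\mathcal A$ for all $i$.
\end{lemma}

\begin{proof}
As $\Gamma$ normalizes $T$, the space $Y(T)$ is a submodule. Let $Y'$ be any
submodule. The condition $c(\Gamma^\circ)\subset Y'\otimes\mathcal A$ says that
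each character in $Y'^\perp\cap\Z^\Sigma$ maps $c(\Gamma^\circ)$ to roots of unity.
These lie in a fixed number field, so they are finite in number. Since
$c(\Gamma^\circ)$ is dense in the connected group $T$, the condition is equivalent
to $Y(T)\subset Y'$. Also $c=c'$ on $\Gamma^\circ$.

If all $c'(g_i)$ lie in $Y'\otimes\mathcal A$, then so does $c'(\Gamma)$, and hence
$Y(T)\subset Y'$. Conversely let $Y(T)\subset Y'$, and work modulo
$Y'\otimes\mathcal A$. There $c'$ is a cocycle of the finite group
$\Gamma/\Gamma^\circ$ with values in a $\Q$-vector space. So $c'(g)=(g-1)w$ for some
$w$. By \eqref{eq:r} we get $ew=\sum_ir_ic'(g_i)=0$. Thus $w$ is fixed by $\Gamma$
and $c'=0$.
\end{proof}

\begin{prop}\label{prop:red}
If $\Gamma\subset\GL(n,\Q)$ acts semisimply, then $\Lie(G)$ can be computed in
polynomial time.
\end{prop}

\begin{proof}
Lemmas \ref{lem:fix} and \ref{lem:ss} give $\s$ and $E$. Apply Theorem
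\ref{thm:rel} to the at most $ns$ numbers $\mu(c(g_i))$. This gives a basis of their
span in $\mathcal A$, and their coordinates. So each $c(g_i)$, and then each
$c'(g_i)$, becomes an explicit tuple of vectors in $\Q^\Sigma$. By Lemma
\ref{lem:centre} the vectors belonging to the $c'(g_i)$ generate the module $Y(T)$.
Lemma \ref{lem:torus} and \eqref{eq:z} now give $\z$.
\end{proof}

\section{Computing the unipotent radical}\label{sec:unip}

Now let $\Gamma\subset\GL(n,\Q)$ be arbitrary. Let $J$ be the radical of the algebra
that it spans, and pass to a basis adapted to the flag of subspaces $J^jV$. Then $G$
is block upper triangular. Let $\pi(g)$ be the block diagonal part of $g$, and put
$l_i=\pi(g_i)$ and $L=\pi(G)$. The $l_i$ generate a dense subgroup of $L$ that acts
semisimply on $V$, so $L$ is reductive.

Let $P$ be the group of all block upper unitriangular matrices. Its Lie algebra is
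graded by distance from the block diagonal, $\p=\bigoplus_{1\le d<n}\p_d$. The group
$U=G\cap P$ is the unipotent radical of $G$; let $\uu=\Lie(U)$.

In general $L$ is not contained in $G$, and our task is to conjugate $G$ so that it
is. Choose $e$, $r_i$ as in \eqref{eq:r} for the operators $\Ad(l_i)$ on $\p$. They
preserve the grading. For $x\in P$ define
$$u_i(x)=xg_ix^{-1}l_i^{-1}\in P,\qquad \Phi(x)=\sum_ir_i\log u_i(x)\in e\p.$$

\begin{lemma}\label{lem:solve}
We can compute in polynomial time an $x\in P(\Q)$ with $\Phi(x)=0$.
\end{lemma}

\begin{proof}
Write $x=1+y_1+\cdots+y_{n-1}$ with $y_d\in\p_d$, and $u_i(1)=1+\sum_ja_{ij}$ with
$a_{ij}\in\p_j$. We have $u_i(x)=x\,u_i(1)\,(l_ixl_i^{-1})^{-1}$. Expanding the
inverse and the logarithm, the component of degree $d$ of $\log u_i(x)$ is a sum of
at most $12^d$ terms. Each term is $\pm1/k$, with $k\leq d$, times a product of
factors $y_j$, $\Ad(l_i)y_j$, $a_{ij}$ whose degrees $j$ add up to $d$. The terms
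involving $y_d$ are $y_d-\Ad(l_i)y_d$. By \eqref{eq:r} they contribute $-ey_d$ to
$\Phi(x)$. So we get a solution by successively taking $y_d$ to be the component of
degree $d$ of $\Phi(1+y_1+\cdots+y_{d-1})$, which lies in $e\p_d$.

It remains to bound the size of the $y_d$. Let $b$ be a common denominator of all
$a_{ij}$, $\Ad(l_i)$ and $r_i/k$ for $k\leq n$. We claim that $b^{5d-3}y_d$ is
integral. By induction, every factor of degree $j$ that occurs in $y_d$ has
denominator dividing $b^{5j-2}$. A product of two or more factors therefore has
denominator dividing $b^{5d-4}$. The only term with one factor is $a_{id}$, for which
the same holds. Applying $r_i/k$ costs one more factor $b$, and the claim follows.

Fix a submultiplicative norm. Let $B\geq1$ bound the norms of the $a_{ij}$, and the
operator norms of the $\Ad(l_i)$ and of the $12^ns\,r_i$. The same induction gives
$\|y_d\|\leq B^{5d-3}$. So all $y_d$ have polynomial size, and each is computed from
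the previous ones by matrix arithmetic.
\end{proof}

\begin{theorem}\label{thm:levi}
If $\Phi(x)=0$ then $xGx^{-1}=xUx^{-1}\rtimes L$. The Lie algebra of $xUx^{-1}$ is
the smallest Lie subalgebra of $\p$ that contains all $\log u_i(x)$ and is stable
under all $\Ad(l_i)$.
\end{theorem}

\begin{proof}
Conjugating the $g_i$ by $x$ changes neither the $l_i$ nor the $r_i$. So we may
assume $x=1$, and we write $u_i=u_i(1)$. We work over $\C$. Let
$$\mathcal Z=\{z\in P\mid L\subset zGz^{-1}\}.$$
In characteristic zero Levi subgroups exist and are conjugate under the unipotent
radical \cite{mostow}. A Levi subgroup of $G$ is also one of $P\rtimes L$, so
$\mathcal Z$ is not empty. It is stable under right multiplication by $U$, and under
left multiplication by elements of $P$ that centralize $L$.

Suppose that $z\in\mathcal Z$ and $\log z\equiv y$ modulo $\p_{>d}$, with $y\in\p_d$.
We construct $z'\in\mathcal Z$ with $\log z'\in\p_{>d}$. Since $z^{-1}Lz\subset G$,
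the element $v_i=g_iz^{-1}l_i^{-1}z$ lies in $U$, and
$u_i=v_i\cdot z^{-1}l_izl_i^{-1}$. The image of $\p_d$ in $\p/\p_{>d}$ is central, so
$$\log u_i\equiv\log v_i+(\Ad(l_i)-1)y\pmod{\p_{>d}}.$$
The space $\uu$ is stable under $z^{-1}Lz$, and $z$ acts trivially on $\p/\p_{>d}$.
Hence $\uu+\p_{>d}$ is stable under $L$, and so under the $r_i$. Apply $r_i$ to the
congruence and sum over $i$. Using $\Phi(1)=0$ and \eqref{eq:r} we find
$ey\in\uu+\p_{>d}$. Choose $w\in\uu$ with $w\equiv ey$ modulo $\p_{>d}$. Since
$(1-e)y$ is fixed by $L$, the element
$$z'=\exp(-(1-e)y)\,z\exp(-w)$$
has the required properties. By induction on $d$ we get $1\in\mathcal Z$, that is,
$L\subset G$.

It follows that $G=U\rtimes L$ and $u_i\in U$. So the Lie algebra $\uu'$ described in
the statement is contained in $\uu$. It is stable under $L$, so $\exp(\uu')L$ is a
closed subgroup of $G$. This subgroup contains every $g_i=u_il_i$. Hence it equals
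$G$, and $\uu'=\uu$.
\end{proof}

\section{Computing the Zariski closure}\label{sec:main}

For $K=\Q$ the Lie algebra of $G$ is obtained as follows.
\begin{enumerate}
\item Bring the $g_i$ to block triangular form as in Section \ref{sec:unip}.
\item Compute $\Lie(L)$ from the $l_i$, by Proposition \ref{prop:red}.
\item Solve $\Phi(x)=0$, by Lemma \ref{lem:solve}.
\item Compute the $\Ad(L)$-module generated by the $\log u_i(x)$, and the Lie algebra
$\uu'$ generated by that module.
\item Return $x^{-1}(\uu'\oplus\Lie(L))x$, written in the original basis.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $g_1,\ldots,g_s\in\GL(n,K)$ be an input of size $\sigma$, let $G$ be the Zariski
closure of the group they generate, and $N=|G/G^\circ|$. There are deterministic
algorithms that
\begin{enumerate}
\item[(a)] compute a basis of $\Lie(G)$ in time $\sigma^{O(1)}$;
\item[(b)] decide whether $h\in\GL(n,K)$ lies in $G^\circ$, in time polynomial in
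$\sigma$ and the size of $h$;
\item[(c)] compute one element of each component of $G$ in time $(\sigma N)^{O(1)}$.
\end{enumerate}
\end{theorem}

\begin{proof}
For $K=\Q$ the five steps above take polynomial time, and Theorem \ref{thm:levi}
shows that the result is correct. In general, regard $K^n$ as a vector space over
$\Q$, and let $G'$ be the Zariski closure of $\Gamma$ in $\GL(n[K:\Q],\C)$. It lies in
the restriction of scalars $R_{K/\Q}\GL_n$, which over $\C$ is a product of copies of
$\GL(n,\C)$ indexed by the embeddings of $K$. The projection belonging to the given
embedding maps $G'$ onto $G$. So $\Lie(G)$ is spanned by the rational points of
$\Lie(G')$, viewed as matrices over $K$. This proves (a).

The group $H=R_{K/\Q}(G^\circ)$ is connected and defined over $\Q$, and
$H(\Q)=G^\circ(K)$. Its Lie algebra is the space of $K$-points of $\Lie(G)$, viewed
over $\Q$. So (b) follows from Proposition \ref{prop:in}.

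For (c), start with the list $\{1\}$. For each $a$ in the list and each $i$, append
$ag_i$ unless $b^{-1}ag_i\in G^\circ$ for some $b$ in the list. The $g_i$ generate the
finite group $G/G^\circ$, so this ends with a set of representatives. It takes at most
$sN^2$ membership tests, on words of length less than $2N$.
\end{proof}

The following bound on the number of components is classical in spirit; the proof is
Minkowski's.

\begin{lemma}\label{lem:N}
Let $G\subset\GL(n,\C)$ be an algebraic group whose component group is generated by
$g_1,\ldots,g_s\in G\cap\GL(n,\Q)$. Then $|G/G^\circ|$ divides $|\GL(n,\F_p)|$ for every
odd prime $p$ that divides no denominator of the $g_i^{\pm1}$. Every prime factor of
$|G/G^\circ|$ is at most $n+1$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a word in the $g_i^{\pm1}$ with $\gamma\equiv1\bmod p$. Its eigenvalues
are congruent to $1$ modulo $p$ in $\overline\Q_p$, so they generate a torsion-free
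group. Hence the closure of $\langle\gamma\rangle$ is connected, and
$\gamma\in G^\circ$. This gives the first statement. Given a prime factor $\ell$, take
$p$ to be a primitive root modulo $\ell$. Then $\ell\mid p^i-1$ for some $i\leq n$, so
$\ell-1\le n$.
\end{proof}

\begin{cor}\label{cor:ideal}
Embed $\GL(n,\C)$ in $\C^{n^2+1}$ by $g\mapsto(g,\det g^{-1})$. The vanishing ideal of
$G$ is generated in degree at most $2^{\sigma^{O(1)}}$, and generators can be computed
in time $2^{\sigma^{O(1)}}$.
\end{cor}

\begin{proof}
Let $G'$ be as in the proof of Theorem \ref{thm:main}. From a Cartan subalgebra of
$\Lie(G')$ we compute the Lie algebra of a maximal torus $T$ of $G'$, and then
$\Lambda(T)$, in polynomial time. So $T$ is parametrized by Laurent monomials of degree
$2^{\sigma^{O(1)}}$. By the Levi decomposition and the density of the big cell, a dense
subset of $G'^\circ$ is a product of $T$ and at most $\dim G'$ unipotent one-parameter
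groups. Projecting to $G$, we get a dominant rational map to $G^\circ$ in
$\sigma^{O(1)}$ variables, of degree $2^{\sigma^{O(1)}}$. By B\'ezout's inequality
$\deg G^\circ\leq2^{\sigma^{O(1)}}$. Lemma \ref{lem:N}, applied to $G'$ with the least
admissible $p$, gives $N\leq2^{\sigma^{O(1)}}$. So $\deg G\leq\delta$ for an explicit
$\delta=2^{\sigma^{O(1)}}$.

The ideal of a smooth equidimensional affine variety is generated by polynomials of
degree at most the degree of the variety \cite{bjs}. As in \cite{nosan}, these can be
found by linear algebra. Indeed, $\Gamma$ acts by translation on the polynomials of
degree at most $\delta$, a space of dimension $2^{\sigma^{O(1)}}$. Those that vanish on
$G$ form the annihilator of the submodule of the dual space generated by evaluation at
$1$.
\end{proof}

\section{Counting the components}\label{sec:count}

We now find $N$ without listing the components. Consider the following problem.
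\begin{enumerate}
\item[(F)] Given generators of a finite group of rational matrices, compute its order
and a set of defining relators in these generators, written as straight-line programs.
\end{enumerate}
Beals and Babai \cite{bb} give Las Vegas polynomial-time algorithms for the order, a
presentation, and constructive membership in such a group. Together these solve (F).

\begin{theorem}\label{thm:count}
Computing $N$, and deciding whether $h\in\GL(n,K)$ lies in $G$, reduce in deterministic
polynomial time to (F). In particular both can be done in Las Vegas polynomial time.
\end{theorem}

We have $h\in G$ if and only if adjoining $h$ to the generators changes neither the
dimension of the closure nor its number of components. So it is enough to compute $N$.

The group $\Gamma\cdot R_{K/\Q}(G^\circ)$ is defined over $\Q$, has component group
$G/G^\circ$, and has a known Lie algebra. So we may assume that $G$ is a group over $\Q$,
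given by $\g=\Lie(G)$ and by rational elements $g_i$ that generate $G/G^\circ$. Next we
pass to block diagonal parts, for the flag defined by the radical of the algebra
generated by $\g$ and the $g_i$. The kernel is unipotent, hence connected, so the
component group does not change. Thus we may assume that $G$ is reductive.

Define $\s$, $C_1$, $A$, $E=\Q[\theta]$ as in Section \ref{sec:red}, with $\theta$ an
integer matrix. All of them are computed from $\g$. Let $S$ be the connected group with
Lie algebra $\s$, and put
$$M=S\cdot(E\otimes\C)^\times,\qquad\m=\Lie(M)=\s\oplus E.$$
Then $M$ is connected, reductive and normalized by $G$. It contains $G^\circ$ as a normal
subgroup, and $M/G^\circ$ is a torus.

Let $\rho$ be the representation of $G$ on the direct sum of $C_1$, the spaces
$(\s^{\otimes j})^{\s}$ for $j\leq5$, and $\det_{E'}\s$. Here $E'$ is the commutant of
$\mathrm{ad}\,\s$ in $\End(\s)$, and $\det_{E'}$ is formed as in \eqref{eq:det}. The
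$\rho(g_i)$ can be computed in polynomial time. Put $G_1=\ker\rho$.

\begin{lemma}\label{lem:ker}
$G^\circ\subset G_1\subset M$.
\end{lemma}

\begin{proof}
The first inclusion is clear. Let $k\in G_1$. It fixes the Casimir tensor of each simple
ideal of $\s\otimes\C$, so it preserves that ideal. On the ideal it has determinant $1$
and fixes all invariant polynomials of degree at most $5$.

No outer automorphism does this. In types $A_r$ ($r\geq2$) and $E_6$ it changes the sign
of the invariant of degree $3$ and $5$ respectively. In type $D_4$ the outer automorphism
group acts faithfully on the quartic invariants. In type $D_r$ with $r\geq5$ an outer
automorphism has determinant $(-1)^{2r-1}=-1$. The other types have none.

So $k=k'z$ with $k'\in S$ and $z$ centralizing $\s$. Both $k$ and $k'$ centralize $C_1$, so
$z\in A\otimes\C$. Hence $z$ lies in the centre $E\otimes\C$.
\end{proof}

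We solve (F) for the finite group $\rho(G)$. Let $k_1,\ldots,k_t\in G_1$ be the values of
the relators on the $g_i$. Then
\begin{equation}\label{eq:N}
N=|\rho(G)|\cdot|G_1/G^\circ|,
\end{equation}
and $G_1/G^\circ\subset M/G^\circ$ is generated by the $G$-conjugates of the cosets
$k_jG^\circ$. The entries of the $k_j$ may have exponentially many digits. We will locate
their cosets from their reductions modulo a small prime.

Let $m_0$ be the number of distinct weights on $V$ of a maximal torus of $M$. Over an
algebraically closed field of characteristic zero, call $X\in\m$ {\em generic} if it has
$m_0$ distinct eigenvalues; no element has more. Every root is a difference of weights.
Hence a generic $X$ is regular semisimple, its centralizer in $M$ is a maximal torus $T_X$,
and its eigenspaces are the weight spaces of $T_X$. For each weight $\mu$ let
$\varepsilon_\mu$ be the projection onto the weight space, and $d_\mu$ its rank. The form
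$\tr(xy)$ is nondegenerate on $\g$ and on $\m$. Let $\pr:\End(V)\to\g$ be the orthogonal
projection, and put
$$\beta_X(\mu,\nu)=\frac{\tr(\pr(\varepsilon_\mu)\varepsilon_\nu)}{d_\mu d_\nu}.$$

\begin{lemma}\label{lem:gram}
The matrix $\beta_X$ is rational, and its set of entries $\mathcal B$ does not depend on
$X$. The characters of $M/G^\circ=T_X/(T_X\cap G^\circ)$ are the products
$\prod_\mu\mu^{a_\mu}$ with $a\in\Z^{m_0}\cap\ker\beta_X$.
\end{lemma}

\begin{proof}
The group $T_X\cap G^\circ$ is a maximal torus of $G^\circ$. As $\pr$ is $M$-equivariant,
$\pr(\varepsilon_\mu)/d_\mu$ lies in its Lie algebra, and represents the weight $\mu$ there
with respect to the trace form. So $\beta_X$ is the Gram matrix of the restricted weights.
The trace form is rational and positive definite on cocharacters. Hence $\beta_X$ is
rational, and its integral kernel consists of the relations among the restricted weights.
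The weights generate the character group of $T_X$, which gives the last statement.
Finally, $\mathcal B$ is independent of $X$ because maximal tori are conjugate.
\end{proof}

Let $\m_\Z=\m\cap M_n(\Z)$. In a Cartan subalgebra of $\m$ we find a generic $X_0\in\m_\Z$.
We compute $\mathcal B$ from $X_0$; each entry involves only two eigenvalues. Now let $p$ be
the least prime greater than $(n+1)^3$ that divides none of the following:
\begin{itemize}
\item the denominators of the $g_i^{\pm1}$, of $\pr$, and of the elements of $\mathcal B$;
\item the numerators of the nonzero differences of elements of $\mathcal B$;
\item the discriminants of the minimal polynomials of $X_0$ and $\theta$;
\item the discriminant of the trace form on $\m_\Z$.
\end{itemize}
The product of these integers has polynomial bit size, so $p\leq\sigma^{O(1)}$. Let
$\kappa$ be the residue field of $\overline\Q_p$. A bar denotes reduction, and
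$\bar\m=\m_\Z\otimes\F_p$.

\begin{lemma}\label{lem:modp}
Let $k\in M(\Q_p)\cap\GL(n,\Z_p)$ have finite order prime to $p$. From $\bar k$ we can
compute in polynomial time an $\bar X\in\bar\m$ that commutes with $\bar k$ and has $m_0$
distinct eigenvalues.
\end{lemma}

\begin{proof}
Let $\OO$ be the ring of integers of a finite unramified extension of $\Q_p$ that contains
the eigenvalues of $X_0$. The projections $\varepsilon_\mu$ for $X_0$ lie in $M_n(\OO)$. So
$\m_\Z\otimes\OO$ is the direct sum of its intersection with $\Lie(T_{X_0})$ and of root
lattices $\OO x_\alpha$. The trace form is unimodular on it, so $\tr(x_\alpha x_{-\alpha})$
is a unit. For the coroot $h_\alpha$, the number $\tr(h_\alpha^2)$ is a positive integer
less than $n^3$, and so it is a unit too. Hence, after scaling by units,
$[x_\alpha,x_{-\alpha}]=h_\alpha$.

As $p>n$, the lattice $\OO^n$ is stable under all divided powers of the $x_{\pm\alpha}$.
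It is also a direct sum of weight lattices. Therefore the representation of $M$ extends to
the split reductive group scheme $\mathcal M$ over $\OO$ defined by the $x_{\pm\alpha}$ for
simple $\alpha$ (\cite[II.1.20]{jantzen}), and $\Lie(\mathcal M)=\m_\Z\otimes\OO$. The group
$\mathcal M(\OO)$ is a maximal bounded subgroup of the points of $M$ over the fraction field
(\cite[\S 3.8]{tits}). So it is the full stabilizer of $\OO^n$, and contains $k$.

Thus $\bar k$ comes from a semisimple element of the connected reductive group
$\mathcal M_\kappa$. Its centralizer $\mf c$ in $\bar\m$ becomes, over $\kappa$, the Lie
algebra of a reductive subgroup of maximal rank. Compute a Cartan subalgebra of $\mf c$.
Over $\kappa$ it is the centralizer in $\mf c$ of a semisimple element. So it is the sum of
the Lie algebra of a maximal torus and some pairs of opposite root spaces. It is nilpotent
and $p\neq2$, so no root spaces occur.

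All maximal tori of $\mathcal M_\kappa$ are conjugate, and $\bar X_0$ has $m_0$ distinct
eigenvalues. Hence the $m_0$ weights are distinct on our Cartan subalgebra. If
$b_0,b_1,\ldots$ is a basis of it, then $\bar X=\sum_i\tau^ib_i$ separates the weights for
all but at most $n^3<p$ values of $\tau\in\F_p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}]
By \eqref{eq:N} it remains to compute $|G_1/G^\circ|$. Let $\Sigma$ be the set of eigenvalues
of $\theta$ in $\overline\Q_p$, which we identify with their distinct reductions. Restriction
to $(E\otimes\overline\Q_p)^\times$ embeds the character group $\mathcal X$ of $M/G^\circ$ in
$\Z^\Sigma$. The group $G$ acts on $\mathcal X$ by permuting $\Sigma$. The permutation given
by $g_i$ can be found modulo $p$, since $g_i\theta g_i^{-1}$ is a $p$-integral polynomial in
$\theta$. By Lemma \ref{lem:N} the order of $G_1/G^\circ$ is prime to $p$. So $G_1/G^\circ$
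embeds in $\Hom(\mathcal X,\kappa^\times)$.

Fix $j$ and evaluate the straight-line program for $k_j$ modulo $p$. In the $p$-adic closure
of $\langle k_j\rangle$ write $k_j=kk'$, where $k$ has finite order prime to $p$ and $k'$
topologically generates a pro-$p$ group. Both lie in $G_1(\Q_p)$, and $k'\in G^\circ$ because
$p\nmid|G_1/G^\circ|$. So $k_jG^\circ=kG^\circ$, and $\bar k$ is the semisimple part of
$\bar k_j$. Compute $\bar X$ by Lemma \ref{lem:modp}.

Lifting $\bar X$ and averaging over $\langle k\rangle$ shows that $\bar X$ is the reduction
of some $X\in\m_\Z\otimes\Z_p$ that commutes with $k$. We do not need to compute $X$. It is
generic, and its eigenvalues are distinct modulo $p$. So its projections $\varepsilon_\mu$
are integral and reduce to those of $\bar X$. From $\bar X$ we therefore know $\beta_X$
modulo $p$. This determines $\beta_X$, since the elements of $\mathcal B$ are distinct
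modulo $p$.

We have $k\in T_X$ and $\theta\in\Lie(T_X)$. So both act by scalars on each weight space, and
we know these scalars modulo $p$. The scalars of $\theta$ define a map from the weights to
$\Sigma$, and hence a map $\Z^{m_0}\to\Z^\Sigma$. By Lemma \ref{lem:gram} it sends
$\Z^{m_0}\cap\ker\beta_X$ onto $\mathcal X$. Thus we can compute a basis of $\mathcal X$,
which we fix once for all $j$. For each basis element $\chi$ we can compute a preimage $a$,
and then
\begin{equation}\label{eq:chi}
\overline{\chi(k_j)}=\prod_\mu\overline{\mu(k)}^{\,a_\mu}.
\end{equation}

We must still say how to compute in $\kappa$. For each prime $\ell$ let $\ell^*$ be its
largest power not exceeding $n$. All eigenvalues above have degree at most $n$ over $\F_p$.
So they lie in the field $\Omega=\bigotimes_{\ell\leq n}\F_{p^{\ell^*}}$. We construct the
factors and their subfields, but use only those subfields of $\Omega$ that have degree at
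most $n^2$. As $p$ is polynomially bounded, constructing these fields and finding roots in
them takes deterministic polynomial time \cite{shoup}. Each entry of $\beta_X$ is computed
in one such subfield.

The product \eqref{eq:chi} is evaluated one prime at a time, and by Lemma \ref{lem:N} only
primes $\ell\leq n+1$ matter. The $\ell$-parts of the elements $\overline{\mu(k)}$, for all
$\mu$ and all $j$, lie in the subfield of degree $(\ell-1)\ell^*\leq n^2$. One of largest
order, say $\ell^v$, generates a group containing the others. Logarithms in this cyclic
$\ell$-group are found digit by digit. Then \eqref{eq:chi} gives the $\ell$-part of each
$k_jG^\circ$ as an explicit element of $\Hom(\mathcal X,\Z/\ell^v\Z)$. The smallest subgroup
containing these elements and stable under the $g_i$ is the Sylow $\ell$-subgroup of
$G_1/G^\circ$. We find it, and its order, by linear algebra modulo $\ell^v$.
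\end{proof}

\section{Examples and remarks}\label{sec:exa}

The first example shows the role of the equation $\Phi(x)=0$. Let
$$g_1=\begin{pmatrix}-1&1\\0&1\end{pmatrix},\qquad
g_2=\begin{pmatrix}-1&a\\0&1\end{pmatrix},$$
with the standard flag. Identify $\p$ with $\Q$ through the upper right entry. Both
$\Ad(l_i)$ act as $-1$, so we can take $r_1=-\frac12$ and $r_2=0$. The $\log u_i(1)$ are $1$
and $a$, and they span $\p$ even when $G$ is finite. Lemma \ref{lem:solve} gives
$y_1=-\frac12$, and the $\log u_i(x)$ are $0$ and $a-1$. So $\dim G=1$ exactly when $a\neq1$.

Next, the degree bound in Corollary \ref{cor:ideal} is optimal up to the polynomial in the
exponent (compare the examples in \cite{nosan}). Let $p_1,\ldots,p_m$ be the first $m\geq2$
primes, and let $\Gamma$ be generated by
$$\diag(p_1^{-1},\,p_1p_2^{-2},\,p_2p_3^{-2},\ldots,p_{m-1}p_m^{-2},\,p_m).$$
The input has size polynomial in $m$, and the relations among the entries are the multiples
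of $(1,1,2,4,\ldots,2^{m-1})$. So distinct characters with exponents less than $2^{m-2}$ in
absolute value are linearly independent on $G$. Hence every polynomial of degree less than
$2^{m-2}$ that vanishes on $G$ vanishes on the whole diagonal torus.

Finally, Theorem \ref{thm:count} cannot be proved by finding a small faithful representation
of $G/G^\circ$. Let $D\subset\GL(2,\Z)$ be dihedral of order $8$, and let $G\subset\GL(2m,\C)$
be generated by the block diagonal group $D^m$ and the torus
$$\{\diag(t_1I_2,\ldots,t_mI_2)\mid t_1\cdots t_m=1\}.$$
This is the closure of a rational group with an input of size polynomial in $m$. Its
component group is extraspecial of order $2^{2m+1}$, and has no faithful complex
representation of degree less than $2^m$.

The algorithms have not been implemented, and we have made no attempt to minimize the
exponents in their running times. A deterministic polynomial-time solution of (F) would make
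Theorem \ref{thm:count} deterministic as well. We do not know whether one exists.

\end{document}
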